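\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Real}{Re}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\df}{:=}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{subsection}

\begin{document}

\title[Bounded groups without maximal overgroups]{Bounded groups of operators on Hilbert space without maximal overgroups}
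\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be the separable infinite-dimensional Hilbert space (real or complex). We prove that $\GL(H)$ has a bounded subgroup which is contained in no maximal bounded subgroup. This answers Wood's problem for $H$ in the negative. The proof rests on a non-unitarisable group, made of the unitary groups of two commuting von Neumann algebras, which is normal in every bounded group containing it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background} In finite dimension every bounded group of operators preserves an inner product. It is therefore contained in a maximal bounded group, namely a conjugate of the orthogonal (or unitary) group. On an infinite-dimensional Hilbert space this remains true for amenable groups \cite{Day, Dixmier}. For other groups the argument breaks down, because a bounded group need not be unitarisable\footnote{That is, it need not preserve an inner product equivalent to the given one.} \cite{EM, PS}.

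In 2006 Wood asked whether, for a Banach space $X$, every bounded subgroup of $\GL(X)$ is contained in a maximal bounded subgroup (see \cite[\S 2]{CFR}). Ferenczi and Rosendal \cite{FR1} gave a negative answer by exhibiting spaces with no maximal bounded subgroup at all. Dilworth and Randrianantoanina \cite{DR} then showed that the answer is also negative for $\ell_p$, $1<p<\infty$, $p \neq 2$. Neither approach applies to Hilbert space, where a counterexample has to be non-unitarisable. To our knowledge the problem has remained open for $\ell_2$. The closest work is \cite{FR2}, which studies the bounded groups containing a classical non-unitarisable representation.

\subsection{Statement of the results} Let $H$ be a separable infinite-dimensional Hilbert space over $\R$ or $\C$.

\begin{theorem} \label{Thm:Main} For every $\epsilon > 0$ there is a countable subgroup $G$ of $\GL(H)$, with $\sup_{g \in G} \| g \| \le 1 + \epsilon$, which is contained in no maximal bounded subgroup of $\GL(H)$.
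\end{theorem}

An equivalent norm is called \textit{maximal} if its isometry group is a maximal bounded subgroup. The theorem thus provides norms on $H$, arbitrarily close to the Euclidean one, whose isometries do not all preserve a common maximal norm.

\subsection{} Here is the mechanism. Suppose that a maximal bounded group acts on a Hilbert space $K$ by upper triangular matrices, with an invariant subspace $A$ having no invariant complement.
\begin{enumerate}
\item If the norm of $A$ is multiplied by $t \le 1$, the group stays bounded, uniformly in $t$. Hence the product of infinitely many copies of it acts boundedly on a Hilbert sum of copies of $K$ whose parameters $t_n$ tend to $0$.
\item \smallskip A bounded group containing this product permutes the summands, and it can only exchange summands with comparable parameters. Its orbits on the set of summands are therefore finite.
\item \smallskip Two finite orbits can always be merged, so that such a group is never maximal.
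\end{enumerate}

\subsection{} Triangular bounded groups without invariant complement are well known: we use a variant of the representation on a tree going back to Pytlik and Szwarc \cite{PS}. The difficulty is that a larger bounded group has no apparent reason to preserve $A$.

To force it to do so we look at the Lie algebra $\fs(\nu)$ of bounded generators of one-parameter groups of isometries of a norm $\nu$, as Kalton and Wood \cite{KW} did in their study of maximal norms. The isometries of $\nu$ normalise $\fs(\nu)$, so that we need a non-unitarisable group generated by such one-parameter groups. Pisier \cite{Pisier} showed that two commuting representations of $C^*$-algebras can each be similar to a $*$-representation without being simultaneously so. In paragraph \ref{par:Gamma} we use Fell's absorption principle to turn the representation on the tree into a pair of this kind. The two unitary groups generate a bounded group $\Gamma$ on a Hilbert space $K$, with Lie algebra $\fg$ and with an invariant subspace $A$.

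\begin{theorem} \label{Thm:Rigidity} For every equivalent $\Gamma$-invariant norm $\nu$ on $K$ we have
$$ \fs(\nu) = \fg. $$
In particular, every bounded group of operators on $K$ containing $\Gamma$ normalises $\Gamma$.
\end{theorem}

Unlike the problem we started from, this one is linear. Matrix units turn it into a question on associative algebras, by a device familiar from root-graded Lie algebras \cite{BM}. Averaging then reduces it to a statement about the tree.

\subsection{} The group of Theorem \ref{Thm:Main} comes out of an alternative: either $\Gamma$ is contained in no maximal bounded subgroup, or we apply the mechanism above to a maximal bounded subgroup containing it. We do not determine which case occurs.

\subsection{Organisation of the paper} Section \ref{sec:Notation} recalls the standard results that we need and defines $\Gamma$. In section \ref{sec:Main} we deduce Theorem \ref{Thm:Main} from Theorem \ref{Thm:Rigidity}. The latter is proved in section \ref{sec:Rigidity}. Both proofs use the facts gathered in section \ref{sec:Preliminary}, which depends only on section \ref{sec:Notation}.

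\section{Conventions, reminders and definitions} \label{sec:Notation}

\subsection{Conventions} All the Hilbert spaces that we construct are complex. In order to treat both fields at once, \textit{operator} means bounded $\R$-linear operator unless otherwise stated, and \textit{norm} means equivalent norm on the underlying real space. A bounded group $G$ preserves the norm $x \mapsto \sup_{g \in G} \| g x\|$. Weak and strong limits of operators refer to the operator topologies.

\subsection{Reminders} \label{par:Reminders} Let $\nu$ be a norm on a Hilbert space.

\begin{itemize}
\item[(a)] An operator $T$ is \textit{skew} if $e^{sT}$ is an isometry of $\nu$ for all $s \in \R$. This holds if and only if $\phi(Tx) = 0$ for every vector $x$ and every real functional $\phi$ norming $x$ (\cite[\S\S 3, 9]{BD}, \cite{Rosenthal}). The skew operators form a weakly closed real Lie algebra $\fs(\nu)$, stable under conjugation by isometries.

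\item[(b)] \smallskip A bounded one-parameter group is unitarisable \cite{Dixmier}. So a skew operator $T$ is antisymmetric for some equivalent inner product, and $\Ker T^2 = \Ker T$. In particular $T$ is zero (resp. of finite rank) as soon as $T^2$ is.

\item[(c)] \smallskip Suppose $\nu$ invariant under complex scalars of modulus $1$. A $\C$-linear operator $S$ is \textit{Hermitian} if $iS$ is skew, that is, if its numerical range is real. Let $\fh(\nu)$ be the complex Lie algebra of operators $T = S_1 + i S_2$ with $S_1$, $S_2$ Hermitian. The norm of an operator is at most $e$ times its numerical radius \cite[\S\S 4, 9]{BD}, hence $\| S_j \|_\nu \le e \| T \|_\nu$. It follows that $\fh(\nu)$ is closed under weak limits of bounded nets, and that $T^\dagger \df S_1 - iS_2$ is well defined. The involution $\dagger$ commutes with conjugation by $\C$-linear isometries, and $[S, T]^\dagger = [T^\dagger, S^\dagger]$.

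If $p$ is a Hermitian idempotent and $T \in \fh(\nu)$, applying $\frac{1}{2}(\ad_p^2 \pm \ad_p)$ gives
\begin{equation} \label{eq:Corner}
pT(1-p), \ (1-p)Tp \in \fh(\nu), \qquad (pT(1-p))^\dagger = (1-p)T^\dagger p.
\end{equation}

\item[(d)] \smallskip A bounded group $G$ of $\C$-linear operators fixes a non-zero vector if and only if it fixes a non-zero functional. Indeed, the norm $\phi \mapsto \sup_{g} \| \phi \circ g\|$ on the dual is invariant and uniformly convex. If $x \neq 0$ is fixed, so is the element of least norm of $\{ \phi : \phi(x) = 1 \}$. The converse follows by duality.

\item[(e)] \smallskip The von Neumann algebra $L(\Delta)$ of a countable group $\Delta$ is the commutant of the right translations on $\ell_2(\Delta)$. It is a factor if the non-trivial conjugacy classes of $\Delta$ are infinite. In a von Neumann algebra every unitary is the exponential of a skew-adjoint element, and every derivation is inner \cite{Sakai}.
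\end{itemize}

\subsection{The representation on the tree} \label{par:Tree} Let $V$ be the vertex set of the regular tree of countably infinite degree, and fix $o \in V$. Write $V = V_0 \sqcup V_1$ according to the parity of the distance to $o$. For $v \neq u$ let $f_u(v)$ be the neighbour of $v$ in the direction of $u$, and put $f \df f_o$.

\begin{itemize}
\item The \textit{branches} at a vertex $u$ are the components of its complement. We identify them once and for all with a single rooted tree. The finitely supported permutations of the branches then form a locally finite group $\Sigma_u$ of automorphisms fixing $u$. Let $\Lambda$ be the countable group generated by all the $\Sigma_u$. It preserves $V_0$ and $V_1$. It is transitive on edges, because $\Sigma_u$ is transitive on the edges at $u$, hence it is transitive on $V_0$ and on $V_1$.

\item \smallskip Let $Z \df \ell_2(V)$, with orthonormal basis $(\delta_v)$. Put $x_w \df \delta_w$ for $w \in V_0$ and $x_v \df \delta_v - \delta_{f(v)}$ for $v \in V_1$. For $u, v \in V$ put
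$$ \delta^u_v \df \begin{cases} x_v + x_{f_u(v)} & \textup{if $v \in V_1$ and $v \neq u$,} \\ x_v & \textup{otherwise.} \end{cases} $$
Thus $\delta_v^o = \delta_v$, and $\delta^u_v = \delta_v$ unless $v \in V_1$ lies on the geodesic $[o, u]$. The operator $\delta_v \mapsto \delta^u_v - \delta_v$ has square zero. Its norm is at most $2$, since its matrix has at most two entries $\pm 1$ in each row and column. So $(\delta^u_v)_{v \in V}$ is a Riesz basis of $Z$, uniformly in $u$.

\item \smallskip For $g \in \Lambda$ define $\sigma(g) x_v \df x_{gv}$. Then $\sigma(g) \delta^u_v = \delta^{gu}_{gv}$, so that $\sigma$ is a representation of $\Lambda$ on $Z$ bounded by $3$. It preserves $\ell_2(V_0)$ and induces the permutation representations on $\ell_2(V_0)$ and on the quotient $\ell_2(V_1)$. Explicitly,
\begin{equation} \label{eq:Cocycle} \sigma(g) \delta_v = \delta_{gv} + \delta_{g f(v)} - \delta_{f(gv)} \qquad (v \in V_1). \end{equation}

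\item \smallskip Let $\psi_u$ be the coordinate of index $u$ in the basis $(\delta^u_v)_v$, so that $\psi_{gu} = \psi_u \circ \sigma(g)^{-1}$. The group $\Sigma_u$ permutes this basis, with infinite orbits apart from $\{ x_u\}$. Its fixed vectors are therefore the multiples of $x_u$, and its fixed functionals are the multiples of $\psi_u$.

For $w \in V_0$ the value $\psi_w(x_v)$ is $1$ if $v = w$, $-1$ if $v$ is adjacent to $w$, and $0$ otherwise. Consequently, for $\zeta = (\zeta_v) \in Z$,
\begin{equation} \label{eq:Psi} \psi_o(\zeta) = \zeta_o, \qquad \psi_w(\zeta) = \zeta_w - \zeta_{f(w)} \quad (w \in V_0, \ w \neq o). \end{equation}
\end{itemize}

\subsection{The group $\Gamma$} \label{par:Gamma} Let $N$ be the group of all finitely supported permutations of the set $V$. A non-trivial automorphism of the tree moves infinitely many vertices, so that $N$ and $\Lambda$ generate a semi-direct product $\Delta = N \rtimes \Lambda$ of permutations of $V$. Every element of $\Delta \smallsetminus \{ 1\}$ has infinitely many conjugates under $N$. We extend $\sigma$ to $\Delta$ trivially on $N$.

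Consider the factor $M \df \textup{M}_3(\C) \otimes L(\Delta)$, acting on $L^2(M) = \textup{M}_3(\C) \otimes \ell_2(\Delta)$. Put
$$ K \df L^2(M) \otimes Z, \qquad A \df L^2(M) \otimes \ell_2(V_0), \qquad B \df L^2(M) \otimes \ell_2(V_1). $$
Let $W$ be the invertible operator $\xi \otimes \delta_h \otimes \zeta \mapsto \xi \otimes \delta_h \otimes \sigma(h) \zeta$ of $K$, and set
$$ \pi(m) \df W (m \otimes 1) W^{-1} \qquad (m \in M). $$
The matrices act through $\pi$ by left multiplication on $\xi$, and we denote by $e_{jk}$ the images of the matrix units. For $g \in \Delta$ we have
$$ \pi(g)(\xi \otimes \delta_h \otimes \zeta) = \xi \otimes \delta_{gh} \otimes \sigma(g) \zeta. $$
Hence $\cL \df \pi(M)$ commutes with the factor $\cR$ of right multiplications by $M$ on $L^2(M)$, tensored with $1_Z$. We define
\begin{align*}
\Gamma &\df \{ \pi(m) r : m \in M, \ r \in \cR \textup{ unitary} \}, \\
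\fg &\df \{ \pi(m) + r : m \in M, \ r \in \cR \textup{ skew-adjoint} \}.
\end{align*}
The group $\Gamma$ is bounded by $9$, it is generated by $\exp \fg$, and it contains the scalars of modulus $1$. Like $W$, its elements preserve $A$ and act unitarily on $A$ and on $K / A = B$. For $g \in \Delta$ the group $\Gamma$ contains
$$ c(g) \colon \xi \otimes \delta_h \otimes \zeta \longmapsto \xi \otimes \delta_{ghg^{-1}} \otimes \sigma(g) \zeta. $$

The locally finite group $N \rtimes \Sigma_o$ acts unitarily on $K$ through $c$. Its space of fixed vectors is $\textup{M}_3(\C) \otimes \delta_1 \otimes \delta_o$, a finite-dimensional subspace of $A$. We denote by $E$ the orthogonal projection onto this space. It is the strong limit of the averages of $c$ over an increasing sequence of finite subgroups.

\section{Proof of Theorem \ref{Thm:Main}} \label{sec:Main}

In this section we take Theorem \ref{Thm:Rigidity} for granted. The notation $\GL$ and the word ``maximal'' refer to the chosen field of scalars.

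\subsection{} We may ignore the requirement that $G$ be countable. Indeed, a bounded group on a separable space has a countable strongly dense subgroup, which preserves the same norms. Since a maximal bounded subgroup is the full isometry group of any norm that it preserves, the two groups lie in the same maximal bounded subgroups.

For $0 < t \le 1$ let $K_t$ be the space $K$ with the Hilbert norm
$$ \| a + b \|_t^2 \df t^2 \| a\|^2 + \| b\|^2 \qquad (a \in A, \ b \in B). $$
An upper triangular operator on $A \oplus B$, with isometric diagonal entries and corner $d \colon B \to A$, has norm at most $1 + t \| d\|$ on $K_t$. If $\Gamma$ is contained in no maximal bounded subgroup of $\GL(K)$, the theorem follows by letting $\Gamma$ act on $K_t$ with $t$ small.

From now on we suppose that $\Gamma$ is contained in a maximal bounded subgroup $\tilde{\Gamma}$. By Theorem \ref{Thm:Rigidity}, $\tilde{\Gamma}$ normalises $\Gamma$. By Proposition \ref{Prop:Normaliser} its elements are upper triangular, and their diagonal entries are multiples of isometries. As $\tilde\Gamma$ is bounded, these entries are isometries. So there is $t$ such that $\tilde{\Gamma}$ is bounded by $1 + \epsilon$ on $K_s$ for every $s \le t$. Put
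$$ H_n \df K_{2^{-n} t}, \qquad H \df \bigoplus_{n \ge 0} H_n, \qquad G \df \prod_{n \ge 0} \tilde{\Gamma}, $$
where the sum is a Hilbert sum. The group $G$ is bounded by $1 + \epsilon$. Let $G' \subset \GL(H)$ be a group containing $G$ and bounded by some constant $C$. We shall show that $G'$ is not maximal.

\subsection{} Let $\nu$ be a $G'$-invariant norm and $P_n$ the projection onto $H_n$. Let $\Gamma_n$ be the copy of $\Gamma$ acting on $H_n$ and trivially on the other summands.

\begin{claim} The group $G'$ permutes the summands $H_n$, with finite orbits.
\end{claim}

\begin{proof}[Proof of the Claim] We first show that every $T \in \fs(\nu)$ commutes with $P_n$. Since $1 - 2P_n \in \Gamma_n$, the operator
$$ S \df P_n T (1 - P_n) + (1 - P_n) T P_n $$
is skew. So is $\gamma S \gamma^{-1} = \gamma P_n S + S P_n \gamma^{-1}$ for every $\gamma \in \Gamma_n$. Replace $\gamma$ by $c(g) \gamma$ and average over the finite subgroups defining $E$. In the limit we find that $E \gamma P_n S + S \gamma^{-1} E$ is skew, where $E$ is extended by $0$ on the other summands. This operator has finite rank, so it vanishes by Corollary \ref{Cor:NoFiniteRank}. Its component in $H_n$ is $E \gamma P_n S$, and Proposition \ref{Prop:Invariant} (\ref{item:Separation}) yields $P_n S = 0$. Then $S^2 = 0$, whence $S = 0$.

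By Theorem \ref{Thm:Rigidity}, the skew operators supported on $H_n$ are exactly those of $\fg$. By Proposition \ref{Prop:Invariant} (\ref{item:Commutant}), an operator commuting with $\fs(\nu)$ acts on each $H_n$ as a complex scalar. The $P_n$ are therefore the minimal non-zero idempotents of the commutant of $\fs(\nu)$, and $G'$ permutes them.

Suppose $g H_n = H_m$ with $g \in G'$. The induced automorphism of $K$ normalises $\fg$, hence $\Gamma$. By Proposition \ref{Prop:Normaliser} it multiplies the original norms of $A$ and of $K/A$ by the same number $\alpha$. For the norms of $H_n$ and $H_m$ these factors become $2^{n-m} \alpha$ and $\alpha$. Both lie in $[C^{-1}, C]$, so that $2^{|n - m|} \le C^2$.
\end{proof}

\subsection{} Choose two distinct orbits $O_1$, $O_2$ and indices $n_i \in O_i$. For each $m \in O_i$ choose an element of $G'$ sending $H_{n_i}$ to $H_m$, and let $j_m \colon K \to H_m$ be its restriction to $H_{n_i}$. The stabiliser of $H_{n_i}$ in $G'$ induces on $K$ a bounded group containing $\tilde{\Gamma}$, hence equal to $\tilde{\Gamma}$. Therefore every $g \in G'$ satisfies, for $m, m' \in O_1 \cup O_2$,
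\begin{equation} \label{eq:Wreath} g H_m = H_{m'} \quad \Longrightarrow \quad j_{m'}^{-1} g j_m \in \tilde{\Gamma}. \end{equation}

Let $F$ be the sum of the $H_m$ for $m \in O_1 \cup O_2$. Let $G''$ be the group of all automorphisms of $F$ which permute these summands and satisfy \eqref{eq:Wreath}. It is bounded because $O_1 \cup O_2$ is finite. The product of $G''$ with the restriction of $G'$ to $F^\perp$ is a bounded group containing $G'$. It is transitive on $O_1 \cup O_2$, so the inclusion is strict. This proves Theorem \ref{Thm:Main}. \qed

\section{Preliminary results} \label{sec:Preliminary}

\subsection{Invariant subspaces} We begin with the representation on the tree.

\begin{lemma} \label{Lemma:Tree} The functionals $\psi_w$, $w \in V_0$, separate the points of $Z$. Every non-zero closed complex subspace of $Z$ invariant under $\sigma$ contains $\ell_2(V_0)$.
\end{lemma}

\begin{proof} Suppose that all the $\psi_w$ vanish at $\zeta$, and let $v \in V_1$. By \eqref{eq:Psi} we have $\zeta_w = \zeta_v$ for the infinitely many $w$ such that $f(w) = v$. Hence $\zeta_v = 0$ for all $v \in V_1$, and then $\zeta = 0$.

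A non-zero invariant subspace thus contains a vector on which $\psi_o$ does not vanish. By averaging over $\Sigma_o$ it contains $\delta_o$, and therefore $\ell_2(V_0)$.
\end{proof}

\begin{proposition} \label{Prop:Invariant} The group $\Gamma$ has the following properties:
\begin{enumerate}
\item \label{item:Separation} for every non-zero $x \in K$ there is $\gamma \in \Gamma$ with $E \gamma x \neq 0$;
\item \label{item:Irreducible} its unitary representations on $A$ and on $K/A$ are irreducible;
\item \label{item:Smallest} every non-zero closed invariant subspace of $K$ contains $A$, so that $\Gamma$ is not unitarisable;
\item \label{item:Commutant} every operator commuting with $\Gamma$ is a complex scalar.
\end{enumerate}
\end{proposition}

\begin{proof} Since $i \in \Gamma$, invariant subspaces are complex and operators commuting with $\Gamma$ are $\C$-linear.

(1) After a right translation, the component of $x$ in $\textup{M}_3(\C) \otimes \delta_1 \otimes Z$ is non-zero. By Lemma \ref{Lemma:Tree} we then have $E c(g) x \neq 0$ for some $g \in \Lambda$.

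(2) Take $u \in V_0$ in the case of $A$, and $u \in V_1$ in the case of $K/A$. The space of vectors fixed by $c(N \rtimes \Sigma_u)$ is $\textup{M}_3(\C) \otimes \delta_1 \otimes \delta_u$. An operator commuting with $\Gamma$ preserves this space. It acts on it as a scalar, because it commutes with left and right multiplications by matrices. The images of this space under $c(\Lambda)$ followed by right translations span a dense subspace, so the operator is a scalar.

(3) A closed invariant subspace is stable under $E$. If it is non-zero, it meets $A$ non-trivially by (1), and contains $A$ by (2). In particular $A$ has no invariant complement.

(4) Such an operator $T$ commutes with $E$ and, as in (2), it acts on the range of $E$ as a scalar $\lambda$. Then $E \gamma (T - \lambda) = (T - \lambda) E \gamma = 0$ for all $\gamma \in \Gamma$, and we conclude by (1).
\end{proof}

\subsection{The normaliser of $\Gamma$}

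\begin{proposition} \label{Prop:Normaliser} An invertible operator $g$ normalising $\Gamma$ preserves $A$. Moreover there is $\alpha > 0$ such that $\alpha^{-1} g$ induces isometries of both $A$ and $K/A$.
\end{proposition}

\begin{proof} We have $gA = A$ by Proposition \ref{Prop:Invariant} (\ref{item:Smallest}). The inner products of $A$ and $K/A$ pulled back by $g$ are $\Gamma$-invariant. By irreducibility, $g$ multiplies the norms of $A$ and $K/A$ by constants $\alpha$ and $\beta$. It remains to show that $\alpha = \beta$.

For $\gamma \in \Gamma$ let $\gamma_A$, $\gamma_B$ be its diagonal entries and $d(\gamma)$ its corner. Put
$$ \kappa \df \inf_{Y} \sup_{\gamma \in \Gamma} \| d(\gamma) + \gamma_A Y - Y \gamma_B \| < \infty, $$
where $Y$ ranges over the operators $B \to A$. The expression inside the norm is the corner of the conjugate of $\gamma$ by $\left( \begin{smallmatrix} 1 & -Y \\ 0 & 1\end{smallmatrix} \right)$. Now $g$ is the product of a diagonal operator and such a unipotent one. The equality $g \Gamma g^{-1} = \Gamma$ therefore gives $\kappa = (\alpha / \beta) \kappa$, and it suffices to prove $\kappa > 0$.

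Fix $Y$ and a unit vector $\eta \in \textup{M}_3(\C) \otimes \delta_1$. For adjacent $w \in V_0$, $v \in V_1$ put
$$ D(w, v) \df \langle \delta_{f(v)}, \delta_w \rangle + \Real \langle Y(\eta \otimes \delta_v), \eta \otimes \delta_w \rangle. $$
For $\gamma = c(h)$ with $h \in \Lambda$, formula \eqref{eq:Cocycle} gives
$$ \Real \langle (d(\gamma) + \gamma_A Y - Y \gamma_B)(\eta \otimes \delta_v), \eta \otimes \delta_{hw} \rangle = D(w, v) - D(hw, hv). $$
Since $Y$ is bounded, $D(o, v)$ tends to $1$ as $v$ runs through the neighbours of $o$. For fixed $v$, $D(w, v)$ tends to $0$ as $w$ runs through the neighbours of $v$. As $\Lambda$ is transitive on edges, we get $\kappa \ge 1$.
\end{proof}

\subsection{Perturbations of finite rank} The decomposition below is of the type considered in \cite{FR1}. We give a proof since we also need the statement about inner products.

\begin{lemma} \label{Lemma:FiniteRank} Let $G$ be a bounded group on a Hilbert space $X$, and let $G_f$ be the normal subgroup of those $g$ for which $g - 1$ has finite rank. Let $X_0$ be the space of vectors fixed by $G_f$. Then $X_0$ has a closed $G$-invariant complement on which $G$ is unitarisable.
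\end{lemma}

\begin{proof} A finitely generated subgroup of $G_f$ is a bounded group inside a finite-dimensional algebra, so it is relatively compact. Average the inner product over its closure, and take a weak cluster point as the subgroup grows. We obtain an equivalent $G_f$-invariant real inner product $q$. The $q$-orthogonal complement $X_1$ of $X_0$ is the closed span of the spaces $F_g \df (g - 1)X$, $g \in G_f$. Hence $X_1$ is $G$-invariant.

Let $\mathcal{C}$ be the commutant of $G_f$ on $X_1$. It preserves each $F_g$. The closed span of $G_f F_g$ is invariant under $G_f$ and $\mathcal{C}$, so its $q$-orthogonal projection $z_g$ is central in $\mathcal{C}$. The algebra $z_g \mathcal{C}$ acts faithfully on $F_g$, so it is finite-dimensional. It follows that $X_1$ is the orthogonal sum of the ranges $Y_i$ of the minimal central idempotents of $\mathcal{C}$, and that the commutant of $G_f$ on each $Y_i$ is finite-dimensional. The group $G$ permutes the $Y_i$.

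Choose one $Y_i$ in each orbit. Its stabiliser acts boundedly on the finite-dimensional space of $G_f$-invariant bounded symmetric forms on $Y_i$. Averaging the restriction of $q$ gives an inner product fixed by the stabiliser, which we transport to the rest of the orbit. All these inner products are equivalent to the restrictions of $q$, with uniform constants. Their sum is the required $G$-invariant inner product on $X_1$.
\end{proof}

\begin{corollary} \label{Cor:NoFiniteRank} Let $X$ be a finite or countable Hilbert sum of copies of $K$, each carrying an equivalent Hilbert norm. Let $\nu$ be a norm on $X$ invariant under the action of $\Gamma$ on each single summand. Then $\fs(\nu)$ contains no non-zero operator of finite rank.
\end{corollary}

\begin{proof} Apply the lemma to the isometry group of $\nu$. The projection onto $X_0$ commutes with each copy of $\Gamma$. It therefore preserves each summand, and it is $0$ or $1$ there by Proposition \ref{Prop:Invariant} (\ref{item:Commutant}). It cannot be $0$, since $\Gamma$ is not unitarisable. Thus $X_0 = X$, and $e^{sT} = 1$ for every skew operator $T$ of finite rank and every $s$.
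\end{proof}

\section{Proof of Theorem \ref{Thm:Rigidity}} \label{sec:Rigidity}

Let $\nu$ be a $\Gamma$-invariant norm on $K$ and write $\fh \df \fh(\nu)$. We have $\fg \subset \fs(\nu)$, hence $\cL + \cR \subset \fh$. The second assertion of the theorem follows from the first: a bounded group containing $\Gamma$ preserves such a norm, so it normalises $\fs(\nu) = \fg$ and the group generated by $\exp \fg$.

\subsection{} Let us first reduce the theorem to a statement about $\C$-linear operators.

\begin{proposition} \label{Prop:Linear} We have $\fh = \cL + \cR$.
\end{proposition}

Admit the proposition. A $\C$-linear skew operator is then of the form $T_1 + i T_2$ with $T_1, T_2 \in \fg$. The operator $iT_2$ is both skew and Hermitian, so it is zero by \ref{par:Reminders} (c). The linear and antilinear parts of a skew operator are skew, because multiplication by $i$ is an isometry. It remains to prove that an antilinear skew operator $T$ vanishes.

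Antilinear skew operators form a complex vector space, since conjugation by $e^{i \theta}$ multiplies them by $e^{2 i \theta}$. Let $p_j \df e_{jj} \in \cL$, and let $q_1, q_2, q_3 \in \cR$ be the right multiplications by the diagonal matrix units. Conjugation by $(\sum_j e^{i \theta_j} p_j)(\sum_k e^{i \phi_k} q_k) \in \Gamma$ multiplies $p_j q_k T p_{j'} q_{k'}$ by $e^{i(\theta_j + \theta_{j'} + \phi_k + \phi_{k'})}$. Such a character involves at most two of the three $\theta_j$ and at most two of the three $\phi_k$. Decomposing $T$ according to these characters, we may therefore assume $T p_j = T q_k = 0$ for some $j$ and $k$.

The operator $[T, iT] = -2i T^2$ is skew and $\C$-linear, so that $T^2 = l + r$ with $l \in \cL$ and $r \in \cR$. For every $r' \in \cR$ we have $[r, r'] p_j = [T^2 p_j, r'] = 0$. Since $[r, r']$ commutes with all the matrix units of $\cL$, it vanishes. As $\cR$ is a factor, $r$ is a scalar and $T^2 \in \cL$. In the same way $T^2 q_k = 0$ now gives $T^2 = 0$, whence $T = 0$.

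\subsection{} We turn to Proposition \ref{Prop:Linear}. From now on all operators are $\C$-linear. Each of them can be written uniquely as $T = \sum e_{jk} t_{jk}$, where the $t_{jk}$ commute with the matrix units. Let $\cA$ be the space of operators $a$ commuting with the matrix units and such that $e_{12} a \in \fh$. It is closed under weak limits of bounded nets and it contains $\pi(L(\Delta))$.

Conjugating by permutation matrices shows that any pair of distinct indices may replace $(1,2)$ in this definition. The identity
$$ [e_{12} a, e_{23} b] = e_{13} ab $$
then shows that $\cA$ is an algebra. By \eqref{eq:Corner} there is an antilinear involution $a \mapsto a^\sharp$ of $\cA$ such that $(e_{jk} a)^\dagger = e_{kj} a^\sharp$ for $j \neq k$. We have $1^\sharp = 1$, and the same identity gives $(ab)^\sharp = b^\sharp a^\sharp$.

\begin{lemma} \label{Lemma:Algebra} We have $\cA = \pi(L(\Delta))$.
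\end{lemma}

Let us deduce the proposition from the lemma. Let $T = \sum e_{jk} t_{jk} \in \fh$ and $j \neq k$. By \eqref{eq:Corner} we have $t_{jk} \in \cA$. Applying this to $[T, e_{jk}]$ gives $t_{jj} - t_{kk} \in \cA$. Hence $T - t_{11} \in \cL$, and $t_{11} \in \fh$. Since $[t_{11}, e_{12} a] = e_{12} [t_{11}, a]$, the bracket with $t_{11}$ preserves $\cA$, and therefore $\cL$. It induces a derivation of $M$, which is inner. Denoting commutants by a prime, we obtain
$$ \fh \subset \cL + \cL'. $$

The roles of $\cL$ and $\cR$ are symmetric. Indeed, the antilinear map
$$ \Theta \colon \xi \otimes \delta_h \otimes \zeta \longmapsto \xi^* \otimes \delta_{h^{-1}} \otimes \sigma(h^{-1}) \bar{\zeta} $$
is an involution. It is the composite of $W$ with the tensor product of the canonical conjugations of $L^2(M)$ and $Z$. So it exchanges $\cL$ and $\cR$, and it normalises $\Gamma$. The inclusion above, applied to the norm $\nu \circ \Theta$, gives $\fh \subset \cR + \cR'$.

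Now write $T \in \fh$ as $l + T'$ with $l \in \cL$ and $T' \in \fh \cap \cL'$. Then write $T' = r + T''$ with $r \in \cR$ and $T'' \in \cR'$. The operator $T'' = T' - r$ also commutes with $\cL$, so it is a scalar by Proposition \ref{Prop:Invariant} (\ref{item:Commutant}). Thus $T \in \cL + \cR$.

\subsection{} We now prove Lemma \ref{Lemma:Algebra}.

\begin{claim} The algebra $\cA$ commutes with $\cR$.
\end{claim}

\begin{proof}[Proof of the Claim] Let $a \in \cA$. It suffices to show that $T \df q e_{12} a (1 - q)$ vanishes for every orthogonal projection $q \in \cR$. By \eqref{eq:Corner} we have $T \in \fh$. Since $T = e_{11} q T$ and $T e_{11} = T q = 0$, we have for $l \in \cL$ and $r \in \cR$
$$ e_{11} q \, l r \, T = [\, qrq, [\, e_{11} l e_{11}, T \,] \,] \in \fh. $$
Taking averages and limits, we get $S \df e_{11} q \gamma' E \gamma T \in \fh$ for all $\gamma, \gamma' \in \Gamma$.

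Suppose $T \neq 0$. By Proposition \ref{Prop:Invariant} (\ref{item:Separation}) we can choose $\gamma$ with $E \gamma T \neq 0$. The range of this operator lies in $A$. The projection $q$ is non-zero on $A$ and commutes with the matrix units, so $e_{11} q$ is non-zero on $A$. Since $A$ is irreducible, we can choose $\gamma'$ with $S \neq 0$.

The operator $S = e_{11} S e_{22}$ has finite rank, and $S^\dagger = e_{22} S^\dagger e_{11}$ by \eqref{eq:Corner}. So $S + S^\dagger$ is a non-zero Hermitian operator whose square $S S^\dagger + S^\dagger S$ has finite rank. By \ref{par:Reminders} (b) it has finite rank itself, contradicting Corollary \ref{Cor:NoFiniteRank}.
\end{proof}

An element $a \in \cA$ thus commutes with left and right multiplications by matrices, and with right translations. So there are operators $a_k$ on $Z$ such that
$$ a(\xi \otimes \delta_h \otimes \zeta) = \sum_{k \in \Delta} \xi \otimes \delta_{kh} \otimes a_k \zeta, \qquad \sum_{k \in \Delta} \| a_k \zeta \|^2 < \infty. $$
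Conjugation by $\pi(n)$, for $n \in N$, replaces $a_k$ by $a_{n^{-1} k n}$. The $N$-conjugacy class of every $k \neq 1$ is infinite. Hence the averages of these conjugates, over finite subgroups exhausting $N$, converge weakly to $1 \otimes a_1$. Put
$$ \cA_0 \df \{ b \colon Z \to Z \ : \ 1 \otimes b \in \cA \}. $$
We have just seen that $a_1 \in \cA_0$, and that $1 \otimes \cA_0$ is the commutant of $\pi(N)$ in $\cA$. Applying the first fact to $a \pi(k)^{-1}$ gives $a_k \sigma(k)^{-1} \in \cA_0$ for every $k$. It is therefore enough to prove the following:

\begin{lemma} \label{Lemma:Scalars} The algebra $\cA_0$ consists of scalars.
\end{lemma}

Indeed, we then have $a_k = \lambda_k \sigma(k)$ with $\lambda_k \in \C$. The operator $W^{-1} a W$ acts only on the factor $\ell_2(\Delta)$, by $\delta_h \mapsto \sum_k \lambda_k \delta_{kh}$. This bounded operator commutes with right translations, so it lies in $L(\Delta)$, and $a \in \pi(L(\Delta))$.

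\subsection{} It remains to prove Lemma \ref{Lemma:Scalars}. The algebra $\cA_0$ is closed under weak limits of bounded nets. It is stable under $\sharp$, because $\sharp$ commutes with conjugation by $\pi(N)$. It is normalised by $\sigma(\Lambda)$, because $\cA$ contains $\pi(\Lambda)$.

Let $G_0$ be the group generated by $\sigma(\Lambda)$ and the operators $e^{isa}$, for $s \in \R$ and $a = a^\sharp \in \cA_0$. This group is bounded. Indeed, $(e_{12} + e_{21})(1 \otimes a)$ is Hermitian, and so is its conjugate $(e_{11} - e_{22})(1 \otimes a)$. Take a non-zero $\eta \in \textup{M}_3(\C) \otimes \delta_1$ with $e_{11} \eta = \eta$. The one-parameter group of isometries defined by the latter operator preserves $\eta \otimes Z$ and acts on it by $e^{isa}$, while $c(g)$ acts on it by $\sigma(g)$.

\begin{claim} The algebra $\cA_0$ contains no non-zero operator of finite rank.
\end{claim}

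\begin{proof}[Proof of the Claim] The group $G_0$ contains the scalars of modulus $1$. By Lemma \ref{Lemma:Tree}, it is not unitarisable and $Z$ has no non-trivial $G_0$-invariant decomposition. Lemma \ref{Lemma:FiniteRank} then shows that every $a = a^\sharp \in \cA_0$ of finite rank is zero. For any $a \in \cA_0$ of finite rank we deduce $a a^\sharp = a^\sharp a = 0$. The Hermitian operator $e_{12} (1 \otimes a) + e_{21} (1 \otimes a^\sharp)$ has therefore square zero, and $a = 0$.
\end{proof}

Fix a vertex $u$. We speak of supports with respect to the basis $(\delta^u_v)_v$. Suppose that $a x_u \notin \C x_u$ for some $a \in \cA_0$. Some transposition $\tau \in \Sigma_u$ of two branches then moves $a x_u$. Put $a' \df a - \sigma(\tau) a \sigma(\tau)^{-1}$. The vector $a' x_u$ is non-zero and supported on these two branches. If $Q$ is the coordinate projection onto the union of the other branches, then $Q a' Q = 0$.

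Choose involutions $\tau_k \in \Sigma_u$ which fix the two branches and send each of the others to infinity. Then $\sigma(\tau_k)$ tends weakly to $1 - Q$. Since $Qa'Q = 0$, the conjugates of $a'$ by $\sigma(\tau_k)$ tend weakly to
$$ a'' \df (1 - Q) a' (1 - Q). $$
We have found $a'' \in \cA_0$, supported on $u$ and two branches, with $a'' x_u \neq 0$.

Similarly, if $\psi_u \circ b \notin \C \psi_u$ for some $b \in \cA_0$, we find $b'' \in \cA_0$, supported on $u$ and two branches, with $\psi_u \circ b'' \neq 0$. If both $a''$ and $b''$ exist, we can make the two pairs of branches disjoint by conjugating $b''$ under $\Sigma_u$. Then
$$ a'' b'' \zeta = \psi_u(b'' \zeta) \, a'' x_u \qquad (\zeta \in Z), $$
so that $a''b''$ has rank one, contrary to the Claim. Therefore either $x_u$ is a common eigenvector of $\cA_0$, or $\psi_u$ is a common eigenfunctional.

In fact both statements hold. Let $\chi_u(a)$ be the corresponding eigenvalue. For $a = a^\sharp$ it is real, since $e^{isa}$ is bounded. The subgroup of $G_0$ generated by $\sigma(\Sigma_u)$ and the $e^{is(a - \chi_u(a))}$ fixes one of $x_u$, $\psi_u$. By \ref{par:Reminders} (d) it fixes both a non-zero vector and a non-zero functional. Being fixed by $\Sigma_u$, these are multiples of $x_u$ and of $\psi_u$. The elements $a = a^\sharp$ span $\cA_0$, so that
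$$ a x_u = \chi_u(a) x_u, \qquad \psi_u \circ a = \chi_u(a) \psi_u \qquad (a \in \cA_0, \ u \in V). $$

Finally, for adjacent $w \in V_0$ and $v \in V_1$ we have $\psi_w(x_v) = -1$. Computing $\psi_w(a x_v)$ in two ways gives $\chi_w = \chi_v$. The tree is connected and the $x_u$ span a dense subspace of $Z$, so every element of $\cA_0$ is a scalar. This establishes Lemma \ref{Lemma:Scalars}, and with it Lemma \ref{Lemma:Algebra}, Proposition \ref{Prop:Linear} and Theorem \ref{Thm:Rigidity}. \qed

\end{document}
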